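\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[The embedding problem for foliations]{Connes' embedding problem for foliations of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equivalence relation of any codimension one foliation, or of any countable group of homeomorphisms of the circle, has a Connes embeddable (QWEP) von Neumann algebra. No smoothness is assumed, and the quasi-invariant measure is arbitrary. The corresponding statement fails for topological foliations of codimension two. We also obtain embeddability for transversely conformal foliations, and show that finitely generated groups of volume preserving or real analytic diffeomorphisms with subexponential growth of derivatives are hyperlinear.
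\end{abstract}

\maketitle

\section{Introduction}

Let $\cR$ be a countable Borel equivalence relation with a quasi-invariant measure $\mu$, and let $L(\cR)$ be its von Neumann algebra \cite{FM}. Foliations are the main geometric source of such relations: two points of a complete transversal are equivalent when they lie on the same leaf. Up to tensoring with $B(\ell^2)$, the algebra $L(\cR)$ is then Connes' algebra of random operators on the leaves (see \cite{C3}, \cite{CK}). We call it the algebra of the foliation.

In \cite{C1}, Connes asked whether every separable II$_1$ factor embeds in an ultrapower of the hyperfinite one. Kirchberg \cite{K} showed that such an embedding exists exactly when the factor is a quotient of a $C^*$-algebra with the weak expectation property. This condition, known as QWEP, makes sense for algebras of any type. That matters here, because foliation algebras are often of type III. We call a von Neumann algebra \emph{embeddable} if it has QWEP. For the interpretation by ultrapowers in type III, see \cite{AHW}.

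Connes' question has a negative answer \cite{JNVWY}. Building on the disproof of the Aldous--Lyons conjecture \cite{BCLV}, \cite{BCV}, Manzoor \cite{Ma} showed that the answer is negative even for algebras of the form $L(\cR)$. This leaves the problem of deciding which geometrically defined relations are embeddable. We solve it for foliations of codimension one, a case for which we know of no earlier general result or separate formulation in print.

The following examples show the range of relations involved.

\begin{enumerate}
\item \textbf{Amenable relations:} A single homeomorphism of the circle, or a Fuchsian group, generates a hyperfinite relation \cite{CFW}. Its algebra is injective, and so embeddable.
\item \textbf{Non-discrete groups:} A countable dense subgroup of $PSL_2(\R)$ generates a relation on the circle which is not amenable for Lebesgue measure \cite{CG}. Injectivity is therefore false in codimension one, even for analytic foliations.
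\item \textbf{Arbitrary homeomorphisms:} Any countable left-orderable group acts faithfully on the line. The group need not be linear, and the natural quasi-invariant measures, such as the stationary ones, can be singular.
\end{enumerate}

All of these fall under one definition.

\begin{definition}
An equivalence relation on a Borel set $X\subseteq\R$ is \emph{monotone} if it is generated by countably many monotone bijections between Borel subsets of $X$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $\cR$ be a monotone equivalence relation and let $\mu$ be any $\sigma$-finite quasi-invariant measure. Then $L(\cR)$ is embeddable. In particular, this holds for every $C^0$ foliation of codimension one with any transverse measure class, and for the orbit relation of every countable group of homeomorphisms of $\R$ or $S^1$.
\end{theorem}

The restriction on the codimension cannot be removed.

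\begin{prop}\label{sharp}
There is a $C^0$ foliation of codimension two on a closed $4$-manifold, with a transverse invariant measure, whose algebra is not embeddable.
\end{prop}

Theorem \ref{main} will be deduced from a statement about differentiable maps which holds in every dimension. Its hypotheses are explained in Definitions \ref{diff} and \ref{amen}.

\begin{theorem}\label{general}
Let $\cR$ be a differentiable equivalence relation on a Borel subset of $\R^n$, with Lebesgue measure. If $\cR$ has amenable derivative, then $L(\cR)$ is embeddable.
\end{theorem}

This applies to every $C^1$ foliation whose holonomy preserves a measurable conformal structure, or a measurable full flag, on the normal bundle. One example is the foliation defined by a polynomial vector field on $\mathbb C^2$, away from its zeros.

The method also says something about groups. A countable group is \emph{hyperlinear} if it embeds in the unitary group of a tracial ultraproduct of matrix algebras. A finitely generated group of diffeomorphisms has \emph{subexponential growth of derivatives} if $\sup_{g,x}e^{-\epsilon|g|}\|Dg(x)\|<\infty$ for every $\epsilon>0$, where $|g|$ is the word length.

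\begin{corollary}\label{groups}
Let $\Gamma$ be a finitely generated group of $C^1$ diffeomorphisms of a closed connected manifold, with subexponential growth of derivatives. If $\Gamma$ preserves a volume form, or consists of real analytic diffeomorphisms, then $\Gamma$ is hyperlinear.
\end{corollary}

The closest earlier results known to us are the following. Elek and Lippner \cite{EL} proved embeddability for sofic relations, which include the treeable ones. Treeability is a condition on the orbits, whereas our hypothesis concerns only the transversal. Charles and Polterovich \cite{CP} used Berezin--Toeplitz quantization to construct asymptotic representations of smooth Hamiltonian diffeomorphisms. Recently, Chaudkhari, Juschenko and Muliarchyk \cite{CJM} proved that Thompson's groups are sofic.

\subsection{Ingredients and main idea of the proof}

The transformations in $\cR$ act on $L^2(\R^n)$ by partial isometries, and they satisfy all their relations exactly. To obtain matrices, we compress these operators to functions of bounded frequency. The compressions are far from multiplicative, because a map which stretches space also changes frequencies.

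This failure can be described precisely. The compressed operators approximate a different relation, namely the lift of $\cR$ to the cotangent bundle, restricted to a set of finite volume. So the lift is always embeddable. We return to $\cR$ by averaging along the fibers, which is possible when the derivatives lie in an amenable group.

In dimension one both hypotheses come for free. The group $GL_1(\R)$ is abelian, and monotone maps are differentiable almost everywhere once $\mu$ is used as the coordinate.

The tools are classical. We use the wave packet transform \cite{CF}, Berezin's positive quantization \cite{Be}, and a weak form of Egorov's theorem (see \cite{Zw}). We prove the estimates we need, since our maps are defined only on measurable sets. Frequency cutoffs were used by Connes \cite{C2} to produce hypertraces, and the averaging step follows Zimmer's construction of conditional expectations for amenable actions \cite{Zi}.

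\subsection{Outline}

Section \ref{technique} contains the embedding of the cotangent lift. In Section \ref{differentiable} we average along the fibers and prove Theorem \ref{general} and Corollary \ref{groups}. Section \ref{monotone} collects two facts about measures and monotone maps on the line. In Section \ref{proof} we prove Theorem \ref{main} and Proposition \ref{sharp}. Section \ref{questions} lists what remains open.

\section{Main technique}\label{technique}

The goal of this section is Lemma \ref{lift}, on which all our positive results depend.

\subsection{Notation}

All equivalence relations are Borel with countable classes, and we freely discard invariant null sets. We write $[x]$ for the class of $x$, and $[[\cR]]$ for the set of partial Borel bijections with graph in $\cR$.

The algebra $L(\cR)$ consists of the essentially bounded measurable fields of operators $S_x\in B(\ell^2[x])$ such that $S_x=S_y$ whenever $y\in[x]$. It depends only on the class of $\mu$. It is generated by $L^\infty(X)$ and the partial isometries $u_g\delta_y=\delta_{gy}$, for $g\in[[\cR]]$. If $\mu$ is invariant, then
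\[
\tau(S)=\int\langle S_x\delta_x,\delta_x\rangle\,d\mu(x)
\]
is a faithful normal semifinite trace. See \cite{FM} for these facts.

We will use the following properties of QWEP. They are due to Kirchberg \cite{K}; see also \cite[Sections 4 and 6]{O}.

\begin{theorem}\label{qwep}
\leavevmode
\begin{enumerate}
\item A von Neumann algebra with separable predual and a faithful normal tracial state is embeddable if and only if it has a trace preserving embedding in a tracial ultraproduct of matrix algebras.
\item Injective algebras have QWEP, and QWEP passes to direct products and to quotients.
\item QWEP passes to the range of a conditional expectation, normal or not.
\item The weak closure of an increasing union of subalgebras with QWEP, not necessarily unital, has QWEP.
\end{enumerate}
\end{theorem}

Until Section \ref{monotone}, subsets of Euclidean space carry Lebesgue measure, denoted $|\cdot|$.

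\begin{definition}\label{diff}
A Borel bijection $g:A\to B$ between Borel subsets of $\R^n$ is \emph{piecewise $C^1$} if it satisfies two conditions:
\begin{enumerate}
\item $g$ and $g^{-1}$ preserve null sets;
\item almost all of $A$ is covered by countably many Borel sets, on each of which $g$ agrees with a $C^1$ diffeomorphism between open subsets of $\R^n$.
\end{enumerate}
An equivalence relation on a Borel set $X\subseteq\R^n$ is \emph{differentiable} if it is generated by countably many such maps.
\end{definition}

A relation generated by countably many local $C^1$ diffeomorphisms of a manifold can be put in this form. Cut the manifold into countably many Borel pieces contained in charts, and place the pieces disjointly in $\R^n$.

Two $C^1$ maps which agree on a set have the same derivative at its density points. Hence a piecewise $C^1$ map $g$ has a well defined invertible derivative $Dg$ almost everywhere. The chain rule holds almost everywhere, and $Dg=I$ almost everywhere on $\Fix(g)$. The \emph{cotangent lift} of $g$ is
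\[
\tilde g(x,\xi)=\bigl(gx,\,(Dg(x)^{T})^{-1}\xi\bigr),\qquad (x,\xi)\in A\times\R^n .
\]
It preserves Lebesgue measure on $\R^{2n}$, because the Jacobians of the base and of the fiber cancel.

If $\cR$ is differentiable, then every element of $[[\cR]]$ is piecewise $C^1$. After we remove an invariant null set, the formula $c(gx,x)=(Dg(x)^T)^{-1}$ defines a Borel cocycle $c:\cR\to GL_n(\R)$. Let $\cS$ be the relation on $Y=X\times\R^n$ given by
\[
(x,\xi)\sim(y,c(y,x)\xi),\qquad y\in[x].
\]
It preserves Lebesgue measure, and the projection $Y\to X$ is a bijection from each $\cS$-class onto an $\cR$-class.

\begin{lemma}\label{lift}
Let $\cR$ be any differentiable equivalence relation, and let $D\subseteq Y$ be a Borel set with $0<|D|<\infty$. Then $1_DL(\cS)1_D$, with the trace $\tau/|D|$, embeds in a tracial ultraproduct of matrix algebras. Consequently $L(\cS)$ is embeddable.
\end{lemma}

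\subsection{Motivating example}

This subsection is informal and is not used in the proofs. Let a group act smoothly on the circle, and let $U_g$ be the associated unitary operators on $L^2(S^1)$. Let $P_N$ be the projection onto the Fourier modes of frequency at most $N$.

If the group consists of rotations, then $P_N$ commutes with every $U_g$, and we get finite dimensional representations. A general diffeomorphism $g$ sends a wave located near $x$, with frequency $N\xi$, to a wave located near $gx$, with frequency about $N\xi/g'(x)$. The matrix $P_NU_gP_N$ keeps this wave if $|\xi|\le1$ and $|\xi/g'(x)|\le1$, and kills it otherwise. It therefore behaves like the partially defined, area preserving map
\[
(x,\xi)\longmapsto(gx,\xi/g'(x))
\]
of the annulus $D=S^1\times[-1,1]$. The proof of Lemma \ref{lift} makes this precise in the Hilbert--Schmidt norm. That norm is weak enough to tolerate measurable domains.

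\subsection{Wave packets}

Fix a real function $\varphi\in C_c^\infty(\R^n)$ with $\|\varphi\|_{L^2}=1$. For $h>0$ and $z=(x,\xi)\in\R^{2n}$, put
\[
\varphi_z(y)=h^{-n/4}\,\varphi\Bigl(\frac{y-x}{\sqrt h}\Bigr)e^{i\xi\cdot y/h},
\qquad
Wf(z)=(2\pi h)^{-n/2}\langle f,\varphi_z\rangle .
\]
We mostly suppress $h$ from the notation, and all limits in this section are taken as $h\to0$.

By Plancherel's formula in the variable $\xi$, the map $W:L^2(\R^n)\to L^2(\R^{2n})$ is an isometry. If $\varphi$ is replaced by another function $\chi\in C_c^\infty(\R^n)$, the same formulas define a map which multiplies norms by $\|\chi\|_{L^2}$.

For $a\in L^\infty(\R^{2n})$, viewed as a multiplication operator, let
\[
T(a)=W^*aW .
\]
Then $\|T(a)\|\le\|a\|_\infty$, $T(a)^*=T(\bar a)$ and $T(a)^*T(a)\le T(|a|^2)$. We rescale the trace and the Hilbert--Schmidt norm by setting
\[
\tau_h=(2\pi h)^n\Tr,\qquad \|S\|_h=\tau_h(S^*S)^{1/2}.
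\]
If $a\in L^1\cap L^\infty$, then $T(a)=(2\pi h)^{-n}\int a(z)\langle\,\cdot\,,\varphi_z\rangle\varphi_z\,dz$ is of trace class. So for every bounded operator $S$,
\begin{equation}\label{trace}
\tau_h(ST(a))=\int a(z)\langle S\varphi_z,\varphi_z\rangle\,dz .
\end{equation}
In particular $\tau_h(T(a))=\int a$, and therefore
\begin{equation}\label{contr}
\|T(a)\|_h\le\|a\|_{L^2}.
\end{equation}

For a piecewise $C^1$ map $g:A\to B$, define an operator $U_g$ on $L^2(\R^n)$ by
\[
(U_gf)(gx)=|\det Dg(x)|^{-1/2}f(x)\quad(x\in A),\qquad U_gf=0\ \text{ outside } B .
\]
It is a partial isometry from $L^2(A)$ onto $L^2(B)$, independent of $h$. We have $U_gU_{g'}=U_{gg'}$ and $U_g^*=U_{g^{-1}}$.

The next lemma says that $U_g$ moves wave packets according to $\tilde g$.

\begin{lemma}\label{packet}
Let $g:A\to B$ be piecewise $C^1$. For almost every $z=(x,\xi)\in A\times\R^n$ the following hold.
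\begin{enumerate}
\item $\langle T(b)U_g\varphi_z,U_g\varphi_z\rangle\to b(\tilde gz)$ for every $b\in C_c(\R^{2n})$.
\item $\langle U_g\varphi_z,\varphi_z\rangle$ tends to $1$ if $gx=x$, and to $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $x$ belongs to, and is a density point of, a set $A_0\subseteq A$ on which $g$ agrees with a $C^1$ diffeomorphism $G$. We may also assume that $Dg(x)=DG(x)$. Write $\tilde gz=(gx,\eta)$.

The function $|\varphi_z|^2$ is $O(h^{-n/2})$ and is supported within distance $O(\sqrt h)$ of $x$. Hence the $L^2$ norm of $\varphi_z$ on the complement of $A_0$ tends to zero, and so $U_g\varphi_z-U_G\varphi_z\to0$. For small $h$, put
\[
\psi=|\det DG(x)|^{-1/2}\,\varphi_z\circ G^{-1},
\]
extended by zero. This is a $C^1$ function supported within distance $O(\sqrt h)$ of $gx$. Since $DG$ is continuous, $U_G\varphi_z-\psi\to0$. We conclude that
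\begin{equation}\label{psi}
\|U_g\varphi_z-\psi\|_{L^2}\to0,\qquad \|\psi\|_{L^2}\to1 .
\end{equation}

For any $w=(y,\zeta)$, differentiating the definition of $\varphi_w$ gives
\begin{equation}\label{deriv}
-ih\,\partial_k\varphi_w=\zeta_k\varphi_w-i\sqrt h\,(\partial_k\varphi)_w .
\end{equation}
Apply this with $w=z$, and use the chain rule and the continuity of $DG$ at $x$. We obtain
\[
\|(-ih\,\partial_k-\eta_k)\psi\|_{L^2}\to0\qquad(1\le k\le n).
\]
Integration by parts and \eqref{deriv} give
\[
(\zeta_k-\eta_k)\langle\psi,\varphi_w\rangle
=\langle(-ih\,\partial_k-\eta_k)\psi,\varphi_w\rangle
-\langle\psi,-i\sqrt h\,(\partial_k\varphi)_w\rangle .
\]
Taking $L^2$ norms in $w$, we find that
\[
\|(\zeta_k-\eta_k)W\psi\|_{L^2}
\le\|(-ih\,\partial_k-\eta_k)\psi\|_{L^2}
+\sqrt h\,\|\partial_k\varphi\|_{L^2}\|\psi\|_{L^2}\longrightarrow0 .
\]
Moreover $W\psi(y,\zeta)=0$ unless $|y-gx|=O(\sqrt h)$. By Chebyshev's inequality, the measures $|W\psi(w)|^2dw$ converge weakly to the unit mass at $\tilde gz$. Since $\langle T(b)\psi,\psi\rangle=\int b\,|W\psi|^2$, item (1) follows from \eqref{psi}.

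If $gx\ne x$, then $\psi$ and $\varphi_z$ have disjoint supports for small $h$, and \eqref{psi} gives (2). If $gx=x$, we may assume that $x$ is a density point of $\Fix(g)$. As $U_g$ is the identity on $L^2(\Fix(g))$, we get $U_g\varphi_z-\varphi_z\to0$. This finishes the proof of (2).
\end{proof}

For two families of operators, write $S\approx S'$ if $\|S-S'\|_h\to0$. This relation is preserved by adjoints, and by multiplication on either side by families which are bounded in operator norm.

\begin{lemma}\label{calculus}
Let $a\in L^1\cap L^\infty(\R^{2n})$.
\begin{enumerate}
\item $\|T(a)\|_h\to\|a\|_{L^2}$, and $T(b)T(a)\approx T(ba)$ for every $b\in L^\infty$.
\end{enumerate}
Suppose in addition that $g:A\to B$ is piecewise $C^1$ and that $a$ vanishes outside $A\times\R^n$. Extend $a\circ\tilde g^{-1}$ by zero outside $B\times\R^n$. Then:
\begin{enumerate}
\setcounter{enumi}{1}
\item $U_gT(a)\approx T(a\circ\tilde g^{-1})U_g$.
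\item $\tau_h(U_gT(a))\to\int_{\Fix(g)\times\R^n}a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (3) follows from \eqref{trace}, Lemma \ref{packet}(2) and dominated convergence. In the same way, Lemma \ref{packet}(1) gives
\begin{equation}\label{key}
\tau_h\bigl(U_g^*T(b)U_gT(a)\bigr)\longrightarrow\int a\cdot(b\circ\tilde g)
\end{equation}
for $b\in C_c$. Both sides are bounded by $\|a\|_{L^2}\|b\|_{L^2}$. For the left side this follows from \eqref{contr}, and for the right side from the fact that $\tilde g$ preserves measure. Hence \eqref{key} holds for all $b\in L^1\cap L^\infty$.

To prove (1), take for $g$ the identity of $\R^n$ and put $b=\bar a$ in \eqref{key}. This gives $\|T(a)\|_h\to\|a\|_{L^2}$, and so
\[
\|(1-WW^*)aW\|_h^2=\tau_h(T(|a|^2))-\|T(a)\|_h^2\longrightarrow0 .
\]
For any $b\in L^\infty$ we have $T(ba)-T(b)T(a)=W^*b\,(1-WW^*)aW$, which proves (1).

To prove (2), let $b=a\circ\tilde g^{-1}$, so that $\|b\|_{L^2}=\|a\|_{L^2}$. Expanding the square and using \eqref{contr}, we get
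\[
\|U_gT(a)-T(b)U_g\|_h^2\le2\|a\|_{L^2}^2-2\operatorname{Re}\tau_h\bigl(U_g^*T(\bar b)U_gT(a)\bigr).
\]
The right side tends to zero by \eqref{key}.
\end{proof}

\subsection{Proof of Lemma \ref{lift}}

\begin{proof}
\textbf{The matrix algebras.} The operator $T(1_D)$ is a positive contraction of trace class. Let $P$ be its spectral projection for the interval $[1/2,1]$, which has finite rank. For $0\le t\le1$ we have $|t-1_{[1/2,1]}(t)|^2\le t-t^2$. Therefore, by Lemma \ref{calculus}(1),
\[
\|T(1_D)-P\|_h^2\le|D|-\|T(1_D)\|_h^2\longrightarrow0 .
\]
So $P\approx T(1_D)$, and $\tau_h(P)=\|P\|_h^2\to|D|$. Let $\mathcal M$ be the tracial ultraproduct, along a free ultrafilter on the sequence $h=1/j$, of the matrix algebras $P\,B(L^2(\R^n))\,P$. Their normalized traces are $\tau_h/\tau_h(P)$.

\textbf{The generators.} Call a pair $(g,a)$ \emph{admissible} if $g\in[[\cR]]$ and $a$ is a bounded measurable function vanishing outside $D\cap\tilde g^{-1}(D)$. The corresponding elements $u_{\tilde g}a$ span a weakly dense unital $*$-subalgebra $\mathcal A$ of $1_DL(\cS)1_D$. They satisfy
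\begin{gather*}
(u_{\tilde g}a)(u_{\tilde g'}a')=u_{\tilde g\tilde g'}\,(a\circ\tilde g')a',
\qquad
(u_{\tilde g}a)^*=u_{\tilde g^{-1}}\,(\bar a\circ\tilde g^{-1}),\\
\tau(u_{\tilde g}a)=\int_{\Fix(g)\times\R^n}a .
\end{gather*}
For an admissible pair, put $V(g,a)=U_gT(a)$. Both $a$ and $b=a\circ\tilde g^{-1}$ vanish outside $D$, so Lemma \ref{calculus} gives
\begin{align*}
V(g,a)P&\approx U_gT(a)T(1_D)\approx V(g,a),\\
PV(g,a)&\approx T(1_D)T(b)U_g\approx T(b)U_g\approx V(g,a).
\end{align*}
Hence $PV(g,a)P\approx V(g,a)$. Let $v(g,a)\in\mathcal M$ be the class of the bounded sequence $PV(g,a)P$.

\textbf{The relations.} Let $(g',a')$ be a second admissible pair, and let $b'=a'\circ\tilde g'^{-1}$. By Lemma \ref{calculus},
\begin{align*}
V(g,a)V(g',a')&\approx U_gT(a)T(b')U_{g'}\approx U_gT(ab')U_{g'}\\
&\approx U_gU_{g'}T\bigl((a\circ\tilde g')a'\bigr)=V\bigl(gg',(a\circ\tilde g')a'\bigr).
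\end{align*}
Similarly,
\[
V(g,a)^*=T(\bar a)U_{g^{-1}}\approx V\bigl(g^{-1},\bar a\circ\tilde g^{-1}\bigr).
\]
So the elements $v(g,a)$ have the same products and adjoints as the elements $u_{\tilde g}a$.

\textbf{The trace.} Write $V=V(g,a)$. Since $P$ and $T(1_D)$ have bounded $\|\cdot\|_h$ norm, and so does $V$, the Cauchy--Schwarz inequality gives
\[
\tau_h(PVP)=\tau_h(PV)=\tau_h(T(1_D)V)+o(1).
\]
We claim that the last trace differs from $\tau_h(V)$ by $o(1)$. Put $Q=1-T(1_D)$, a positive contraction. By \eqref{trace} and the Cauchy--Schwarz inequality,
\begin{align*}
|\tau_h(QV)|^2
&\le\|a\|_{L^1}\int|a(z)|\,\|QU_g\varphi_z\|^2\,dz\\
&\le\|a\|_{L^1}\int|a(z)|\,\langle QU_g\varphi_z,U_g\varphi_z\rangle\,dz\\
&\le\|a\|_{L^1}\Bigl(\|a\|_{L^1}-\tau_h\bigl(U_g^*T(1_D)U_gT(|a|)\bigr)\Bigr).
\end{align*}
This tends to zero by \eqref{key}, because $1_D\circ\tilde g=1$ wherever $a\ne0$. The claim follows. By Lemma \ref{calculus}(3), the trace of $v(g,a)$ in $\mathcal M$ is therefore $\tau(u_{\tilde g}a)/|D|$.

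\textbf{Conclusion.} The last two steps show that $\sum_iu_{\tilde g_i}a_i$ and $\sum_iv(g_i,a_i)$ have the same $2$-norm for the normalized traces. So $u_{\tilde g}a\mapsto v(g,a)$ extends to a well defined, trace preserving, unital $*$-homomorphism $\mathcal A\to\mathcal M$. Both traces are faithful and normal, so this homomorphism extends to an embedding of $1_DL(\cS)1_D$.

Finally, let $D$ increase to $Y$ and apply items (1) and (4) of Theorem \ref{qwep}. This shows that $L(\cS)$ is embeddable.
\end{proof}

\section{Differentiable case}\label{differentiable}

Lemma \ref{lift} needs no hypothesis on the derivatives. To descend from $\cS$ to $\cR$, we need a way of averaging over the cotangent spaces.

\begin{definition}\label{amen}
A differentiable relation $\cR$ has \emph{amenable derivative} if there are absolutely continuous probability measures $\rho^j_x$ on $\R^n$, for $j\ge1$, depending measurably on $x\in X$, such that
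\[
\|c(y,x)_*\rho_x^j-\rho_y^j\|\longrightarrow0\qquad(j\to\infty)
\]
for almost every $x$ and every $y\in[x]$. The norm is the total variation.
\end{definition}

This does not require $\cR$ itself to be amenable.

\subsection{Examples}

\subsubsection{Amenable structure group}\label{structure}

Suppose that, after a measurable change of basis in each fiber, $c$ takes values in a closed amenable subgroup $H\subseteq GL_n(\R)$. Choose probability densities $f_j$ on $H$, with respect to left Haar measure, such that $\|kf_j-f_j\|_{L^1}\to0$ for every $k\in H$. Fix any absolutely continuous probability measure $\rho$ on $\R^n$. In the new bases, set
\[
\rho_x^j=\int_Hf_j(k)\,k_*\rho\,dk .
\]
These measures satisfy Definition \ref{amen}.

The conformal group and the group of triangular matrices are amenable. This justifies the examples given after Theorem \ref{general}. Taking $H=GL_1(\R)$, we see that \emph{every differentiable relation on the line has amenable derivative}.

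\subsubsection{Subexponential growth}\label{subexp}

Let $\Gamma$ act on a closed Riemannian $n$-manifold $M$, with subexponential growth of derivatives. Here $Y=T^*M$, with Liouville measure. Consider the usual Lyapunov norms
\[
|\xi|_\epsilon=\sup_{g\in\Gamma}e^{-\epsilon|g|}\,|\tilde g\xi| .
\]
They satisfy $|\xi|\le|\xi|_\epsilon\le C_\epsilon|\xi|$, so the bundle $D_\epsilon$ of their unit balls has finite positive measure. Since $|\tilde g\xi|_\epsilon\le e^{\epsilon|g|}|\xi|_\epsilon$, we have
\begin{equation}\label{folner}
e^{-\epsilon|g|}D_\epsilon\subseteq\tilde gD_\epsilon\subseteq e^{\epsilon|g|}D_\epsilon ,
\end{equation}
where the scalars act on the fibers. Thus the uniform probability measures on the fibers of $D_{1/j}$ satisfy Definition \ref{amen}.

\subsection{Proof of Theorem \ref{general}}

\begin{proof}
By Lemma \ref{lift} and Theorem \ref{qwep}(3), it is enough to find a conditional expectation from $L(\cS)$ onto a copy of $L(\cR)$.

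Use the projection $Y\to X$ to identify $\ell^2[(x,\xi)]$ with $\ell^2[x]$. An element of $L(\cS)$ is then a bounded measurable field $S_{x,\xi}\in B(\ell^2[x])$ with
\begin{equation}\label{inv}
S_{x,\xi}=S_{y,\,c(y,x)\xi}\qquad(y\in[x]).
\end{equation}
The fields which do not depend on $\xi$ form a copy of $L(\cR)$.

Let $\mathcal B$ be the von Neumann algebra of all bounded measurable fields $S_x\in B(\ell^2[x])$, with no invariance condition. Define $E_j:L(\cS)\to\mathcal B$ by
\[
E_j(S)_x=\int S_{x,\xi}\,d\rho_x^j(\xi).
\]
This is well defined because $\rho^j_x$ is absolutely continuous. The map $E_j$ is unital and completely positive, and it fixes $L(\cR)$ pointwise. Let $E$ be the pointwise ultraweak limit of the $E_j$ along a free ultrafilter. It has the same three properties, so we only need to show that its range lies in $L(\cR)$.

For $g\in[[\cR]]$, define $\beta_g:\mathcal B\to\mathcal B$ by $\beta_g(S)_x=S_x-S_{gx}$ for $x\in\dom g$, and by zero elsewhere. This map is ultraweakly continuous, because $g$ preserves the measure class. For $S\in L(\cS)$ and almost every $x\in\dom g$, equation \eqref{inv} gives
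\[
\|\beta_g(E_jS)_x\|\le\|S\|\,\|c(gx,x)_*\rho_x^j-\rho_{gx}^j\|\longrightarrow0 .
\]
By dominated convergence, $\beta_g(E_jS)\to0$ ultraweakly. Hence $\beta_g(ES)=0$. The graphs of countably many such $g$ cover $\cR$, so $ES\in L(\cR)$.
\end{proof}

\subsection{Proof of Corollary \ref{groups}}

\begin{proof}
Let $\cR$ be the orbit relation of $\Gamma$. By \ref{subexp} and Theorem \ref{general}, $L(\cR)$ is embeddable.

Suppose first that $\Gamma$ preserves a volume form. Then $L(\cR)$ has a faithful normal tracial state. The homomorphism $g\mapsto u_g$ is injective, since a nontrivial diffeomorphism moves a set of positive volume. So $\Gamma$ is hyperlinear by Theorem \ref{qwep}(1).

Suppose now that the action is analytic. Then $\Fix(g)$ is a null set for $g\ne e$. Let $N_\epsilon=1_{D_\epsilon}L(\cS)1_{D_\epsilon}$, with its normalized trace, and let $v_g=1_{D_\epsilon}u_{\tilde g}1_{D_\epsilon}$. We have $v_e=1$ and $v_g^*=v_{g^{-1}}$, and $v_g$ has trace zero for $g\ne e$. By \eqref{folner},
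\[
\|v_gv_{g'}-v_{gg'}\|_2^2\le\frac{|D_\epsilon\setminus\tilde g'^{-1}D_\epsilon|}{|D_\epsilon|}\le1-e^{-n\epsilon|g'|}.
\]
So $\Gamma$ embeds in the unitary group of the tracial ultraproduct of the algebras $N_{1/j}$. This ultraproduct has QWEP, by Lemma \ref{lift} and Theorem \ref{qwep}(2). The von Neumann subalgebra generated by $\Gamma$ has separable predual, and it is the range of a trace preserving conditional expectation. Items (3) and (1) of Theorem \ref{qwep} complete the proof.
\end{proof}

\section{Measures and monotone maps}\label{monotone}

We need two elementary facts in order to pass from monotone relations to differentiable ones.

\subsection{Straightening the measure}

The first is the familiar use of the distribution function as a coordinate.

\begin{lemma}\label{straight}
Let $\cR$ be a monotone relation with a quasi-invariant probability measure $\mu$ without atoms. After an invariant null set is removed, $(\cR,\mu)$ is isomorphic to a monotone relation on a Borel subset of $[0,1]$ with Lebesgue measure.
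\end{lemma}

\begin{proof}
The function $F(x)=\mu((-\infty,x])$ is continuous and nondecreasing, and it sends $\mu$ to Lebesgue measure on $[0,1]$. Only countably many level sets of $F$ contain more than one point, and each of them is $\mu$-null. Remove the saturation of their union, which is null by quasi-invariance.

On the remaining set $F$ is strictly increasing, so it is a Borel isomorphism onto a Borel subset of $[0,1]$. The conjugate of a monotone map by $F$ is again monotone.
\end{proof}

\subsection{Automatic differentiability}

The second fact rests on the Lusin-type theorem of Whitney and Federer (see \cite[3.1.16]{Fe}). It states that a function on $[0,1]$ which is differentiable almost everywhere agrees with a $C^1$ function outside a set of arbitrarily small measure.

\begin{lemma}\label{lusin}
Let $g:A\to B$ be a monotone bijection between Borel subsets of $[0,1]$. If $g$ and $g^{-1}$ preserve Lebesgue null sets, then $g$ is piecewise $C^1$.
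\end{lemma}

\begin{proof}
After composing with a reflection, we may assume that $g$ is increasing. The formula
\[
\hat g(x)=\sup\bigl(\{0\}\cup g(A\cap[0,x])\bigr)
\]
extends $g$ to a nondecreasing function on $[0,1]$. By Lebesgue's theorem, $\hat g$ is differentiable almost everywhere. So there are Borel sets $A_i\subseteq A$, covering almost all of $A$, and $C^1$ functions $G_i$ with $g=G_i$ on $A_i$.

Let $Z_i=\{x\in A_i:G_i'(x)=0\}$. Then $|g(Z_i)|\le\int_{Z_i}|G_i'|=0$. Since $g^{-1}$ preserves null sets, $Z_i$ is null. The open set $\{G_i'\ne0\}$ has countably many components, and $G_i$ is a diffeomorphism on each of them. Intersecting these components with $A_i$ gives the pieces required by Definition \ref{diff}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replace $\mu$ by an equivalent finite measure. The set of atoms of $\mu$ is invariant, by quasi-invariance. So $L(\cR)$ is the direct sum of an atomic part and a nonatomic part.

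The atomic part is a product of algebras $B(\ell^2[x])$, and is therefore injective. By Theorem \ref{qwep}(2), we may assume that $\mu$ is a probability measure without atoms.

By Lemma \ref{straight}, we may further assume that $\mu$ is Lebesgue measure on a subset of $[0,1]$. The generators of $\cR$ and their inverses preserve null sets, because $\mu$ is quasi-invariant. Lemma \ref{lusin} then shows that $\cR$ is differentiable. It has amenable derivative by \ref{structure}, and Theorem \ref{general} applies.

It remains to check the special cases in the statement. A homeomorphism of $\R$ is monotone. If we identify the circle with $[0,1)$, a homeomorphism of the circle splits into at most two monotone pieces.

For a codimension one foliation, choose a countable regular foliated atlas and place its local transversals as disjoint intervals in $\R$. The relation of lying on the same leaf is generated by the transverse coordinate changes. These are homeomorphisms between open subsets of $\R$, so they are monotone on each of the countably many components of their domains.
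\end{proof}

We now turn to codimension two. We use the theorem of Manzoor \cite{Ma}: there is a countable equivalence relation $\mathcal Q$, preserving a probability measure, such that $L(\mathcal Q)$ is not embeddable.

\begin{proof}[Proof of Proposition \ref{sharp}]
By \cite{FM}, $\mathcal Q$ is generated by a sequence of measure preserving automorphisms. Let $\mathcal Q_k$ be the relation generated by the first $k$ of them. The algebras $L(\mathcal Q_k)$ increase and generate $L(\mathcal Q)$. By Theorem \ref{qwep}(4), one of them is not embeddable. Fix such a $k$.

The relation $\mathcal Q_k$ comes from an action of the free group $F_k$. Identify the underlying space with a Borel subset of $2^{\mathbb N}$. The map $x\mapsto(g^{-1}x)_{g\in F_k}$ embeds this action equivariantly in the shift on $K=(2^{\mathbb N})^{F_k}$, and we push the invariant measure forward to $K$.

The space $K$ is a Cantor set, and we realize it as a subset of $S^2$. It is classical that every homeomorphism of a Cantor set in $S^2$ extends to a homeomorphism of $S^2$ (see \cite[Chapter 13]{Mo}). Extending the $k$ generators gives an action of $F_k$ on $S^2$. This action preserves a probability measure carried by $K$, and the resulting measured relation is $\mathcal Q_k$.

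The fundamental group of the closed orientable surface of genus $k$ maps onto $F_k$. The suspension of the corresponding action is a foliated $S^2$-bundle over this surface. A fiber is a complete transversal, and the algebra of the foliation is $L(\mathcal Q_k)$.
\end{proof}

\section{Questions and Remarks}\label{questions}

\subsection{Higher codimension}

We do not settle the embedding problem for smooth foliations of codimension at least two. The example in Proposition \ref{sharp} is only topological. Lemma \ref{lift} holds for every smooth foliation, but our descent from $\cS$ to $\cR$ requires an amenable derivative.

\subsubsection{Question} Is the algebra of every smooth foliation, with the Lebesgue measure class, embeddable?

\subsection{Soficity}

Our approximations are by matrices and not by permutations. A natural attempt to obtain permutations is to round the maps to a fine grid. However, the rounding errors need not cancel along a relation.

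\subsubsection{Question} Is every monotone equivalence relation with an invariant probability measure sofic, in the sense of \cite{EL}?

\subsection{Holonomy}

One can also build a von Neumann algebra from the holonomy coverings of the leaves. It agrees with the algebra studied here when almost every leaf has trivial holonomy. This is the case for transversely real analytic foliations with the Lebesgue measure class. In general that algebra also involves the holonomy groups, which the operators $U_g$ do not detect, and our results make no claim about it.

\end{document}
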